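\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\bN{\mathbb N}
\newcommand\bF{\mathbb F}
\newcommand\fk[1]{\mathfrak{#1}}
\newcommand\CS{\mathcal S}
\newcommand\CT{\mathcal T}
\newcommand\CN{\mathcal N}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\hot{\mathbin{\widehat\otimes}}
\newcommand\St{\mathrm{St}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\sgn{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Arthur Packets and the Dual Pair Correspondence for Real Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
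\maketitle

\section{Introduction}

The subject of this paper is the Adams conjecture, which predicts that the $\Theta$-correspondence carries Arthur packets to Arthur packets. We work with the real dual pairs $U(p,q)\times U(r,s)$ and $Sp(2n,\bR)\times O(p,q)$, $p+q$ even, with no restriction on their sizes.

Let $(G,G')$ be such a pair. Langlands parameters of the two groups are representations of a Weil group, of dimensions $N$ and $N'$. Order the pair so that $d=N'-N\ge0$, and put $l=(d-1)/2$. Up to the usual twists, a parameter $\phi$ of $G$ gives the parameter
\[
\phi'=\phi\oplus|\cdot|^{l}\oplus|\cdot|^{l-1}\oplus\dots\oplus|\cdot|^{-l}
\]
of $G'$. The correspondence does not always send the $L$-packet of $\phi$ to that of $\phi'$. This fails already when $G$ is trivial and $G'$ is not quasisplit. Adams \cite{A} proposed to use Arthur packets instead. His statement leaves out most representations, and it too can fail.

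In \cite{ABV}, \emph{every} parameter $\phi$ is given a micro-packet $\Pi(\phi)$. It contains the $L$-packet, and its members $\pi$ come with multiplicities $m(\pi,\phi)$. The Arthur packet of $\psi$ is $\Pi(\phi_\psi)$. So the general problem is to decide when $\theta$ sends $\Pi(\phi)$ to $\Pi(\phi')$. The answer we give is in terms of the standard $L$-factor.

\begin{definition}
An irreducible representation $\pi$ \textbf{matches} $\phi$ if $L(s,\pi)$ and $L(s,\phi)$ have poles of the same order at each of $s=l+1,\ l+2,\dots$
\end{definition}

Theorem \ref{t:main} says that $m(\theta(\pi),\phi')=m(\pi,\phi)$ whenever $\pi$ matches $\phi$ and $\theta(\pi)\neq0$. It also says that every member of $\Pi(\phi')$ which matches $\phi'$ is a lift. There are three consequences.
\begin{enumerate}
\item Every nonzero theta lift is functorial. If $\pi$ has Langlands parameter $\phi$, then $\theta(\pi)$ is in $\Pi(\phi')$, with multiplicity one.
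\item If $L(s,\phi)$ has no pole at $l+1,l+2,\dots$, then $\theta$ is a multiplicity preserving bijection of packets, once the real form $G$ is allowed to vary. For an Arthur parameter this is both the inclusion and the exhaustion conjectured by Adams, under an explicit inequality.
\item The micro-packets determine which representations of $G'$ occur in the correspondence, and the Langlands parameters of their lifts.
\end{enumerate}

\bigskip
Our starting point is \cite{B}. There unipotent representations of complex classical groups are obtained from chains of dual pairs, each step adding a column to a nilpotent orbit, and the real groups are left for later. The geometric part of this paper is the mirror image of that construction. On the dual side a theta lift adds a \emph{row} to a nilpotent orbit. For large $d$, the correspondence turns out to be the restriction of characteristic cycles to the Kraft--Procesi slice which removes that row. The passage from large $d$ to all $d$ uses a cancellation argument taken from Bongartz's work on quivers \cite{Bo}.

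\bigskip
Adams proved his conjecture for discrete series in the stable range, and Li \cite{Li} treated sufficiently regular discrete series in general. For unitary groups, Cossutta \cite{C} treated further cohomologically induced modules, Paul and Trapa \cite{PT} the characters, and Ichino \cite{I} the tempered representations, assuming Arthur's multiplicity formula. For Arthur parameters and large $d$, and in particular for unipotent packets, M\oe glin \cite{M3} used global methods. Special unipotent representations are constructed by theta lifting in \cite{BMSZ}. The $p$-adic conjecture was analyzed by M\oe glin \cite{M2}, whose inequality is the analogue of ours, and by Baki\'c and Hanzer \cite{BH}. The use of micro-packets was put forward, for $p$-adic groups, by Hazeltine \cite{Ha}. For the comparison of the packets of \cite{ABV} with Arthur's, see \cite{AAM}. The arguments below are local, and they apply to all parameters.

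The matching condition cannot be dropped. In Example \ref{e:sharp} it is necessary and sufficient, for every $d$. We do not prove that it is necessary for all Arthur parameters. The quaternionic and metaplectic pairs are not treated.

\section{Micro-packets}

This section fixes notation and collects known facts. Modules are Harish-Chandra modules of finite length, or their smooth globalizations.

\subsection{The Groups}
Let $\bF=\bR$ or $\bC$, with $|z|=z\bar z$ in the second case. If $\bF=\bC$, one of the spaces $V,V'$ is hermitian and the other skew hermitian. If $\bF=\bR$, one is symplectic and the other quadratic of even dimension. Their dimensions are $n,n'$ and their isometry groups are $G,G'$. Then $N=n+1$ if $V$ is symplectic, and $N=n$ otherwise. Write $\mathbb H$ for a hyperbolic plane.

The usual splitting of the metaplectic cover involves characters $\chi_V,\chi_{V'}$ of $\bF^\times$. The character is the discriminant for a quadratic space, is trivial for a symplectic space, and is chosen as in \cite{I} when $\bF=\bC$. We absorb these in the notation. Parameters and infinitesimal characters of $G$ are twisted by $\chi_{V'}^{-1}$. For a representation $\Sigma$ of $GL(k,\bF)$, the module $\Sigma\rtimes\tau$ is the normalized induction of $\Sigma\chi_{V'}\otimes\tau$. The same goes for $G'$.

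\subsection{Langlands Parameters}\label{s:lang}
Put $\Sigma^*(g)=\Sigma({}^t\bar g^{-1})$. If $\Sigma$ and $Y$ are irreducible, every irreducible quotient of $\Sigma\rtimes Y$ embeds in $\Sigma^*\rtimes Y$, by the involution of \cite{MVW}.

An irreducible $\pi$ is the unique irreducible quotient of some $\Sigma\rtimes\tau$, with $\Sigma$ irreducible with positive exponents and $\tau$ irreducible tempered. Let $\phi_\pi$ be its parameter, and $L(s,\pi)=L(s,\phi_\pi)$. If $\xi$ is irreducible with positive exponents, $\pi+\xi$ is the representation obtained by adjoining the Langlands data of $\xi$ to those of $\Sigma$. Let $\nu_1\ge\nu_2\ge\cdots$ be the exponents of $\Sigma$, followed by zeros, and put
\[
\nu_c(\pi)=\sum_i\max(\nu_i-c,0),\qquad c>0.
\]
Define $\nu_c(\xi)$ in the same way. We use two facts from \cite[Chapters 4, 5]{W}.
\begin{enumerate}
\item[(L1)] $\pi$ occurs once in its standard module, and the other constituents have smaller $\sum\nu_i^2$.
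\item[(L2)] If $\mu$ is the real part of a normalized weight of the Jacquet module of $\pi$, then $-(\mu_1+\dots+\mu_k)\le\nu_1+\dots+\nu_k$ for all $k$.
\end{enumerate}

Let $I(\phi)$ be the sum, in the Grothendieck group, of the standard modules of $G$ with parameter $\phi$. When $G$ is orthogonal, parameters are taken up to $O(N,\bC)$, and $I(\phi)$ is induced from the corresponding sum for $SO(V)$. If $\phi=\phi_1\oplus\phi_0\oplus\phi_1^*$ and $\delta$ is the standard module of $GL(k,\bF)$ with parameter $\phi_1$, then
\begin{equation}\label{eq:std}
I(\phi)=\delta\rtimes I(\phi_0).
\end{equation}
Both sides are zero if $k$ exceeds the Witt index. One can always take $\phi_0$ to be a discrete series parameter.

\subsection{Geometric Parameters}\label{s:geom}
The reference is \cite{ABV}. Let $\la$ be the infinitesimal character of $\phi$, and $H$ the centralizer of $e^{2\pi i\la}$ in $GL(N,\bC)$ or $O(N,\bC)$. The parameter determines an involution of $H$, with fixed group $K^\vee$ and decomposition $\fk h=\fk k^\vee+\fk s$. It also determines a point of the partial flag variety $X$ of $H$ defined by $\la$. Each $F\in X$ gives a parameter $\phi_F$. The $K^\vee$-orbits $S_\phi$ classify the parameters with the given $\la$ and the given involution.

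The variety $X$ is a product over classes of eigenvalues of $\la$ modulo $\bZ$. All our constructions take place in the factor for the class $l+\bZ$; the other factors are carried along, and we suppress them. So $X$ consists of decreasing flags $F=(F_j)_{j\in l+\bZ}$ in a quadratic space $E$, where $\dim F_j/F_{j+1}$ is the multiplicity of the eigenvalue $j$.
\begin{itemize}
\item If $\bF=\bC$, then $H=GL(E)$ and $K^\vee=O(E)$. Put $R_j=F_j\cap F_{1-j}^\perp$.
\item If $\bF=\bR$, then $H=O(E)$, $K^\vee=O(E^+)\times O(E^-)$ and $F_j^\perp=F_{1-j}$. The summand $|\cdot|^j\sgn^\epsilon$ lies in $E^{(-1)^{j+\epsilon}}$. Put $R_j=F_j\cap E^{(-1)^j}$.
\end{itemize}
In both cases $\dim R_j-\dim R_{1-j}$ does not depend on $F$. Put $h_j(\phi)=\dim R_j$ and $h_j(\pi)=h_j(\phi_\pi)$. Inspecting the gamma factors, one summand at a time, gives
\[
h_j(\phi)=\text{the order of the pole of }L(s,\phi)\text{ at }s=j .
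\]
The function $h_j$ is upper semicontinuous on $X$. So is $\nu_c$. Indeed, it is the sum of $\max(\operatorname{Re}(p+q)/2-c,0)$ over the characters $z^p\bar z^q$ in $\phi|_{\bC^\times}$. By convexity, this is a nonnegative combination of the numbers of characters with $p\in a+\bN$ and $q\in b+\bN$, and those numbers are dimensions of intersections of flag spaces.

\subsection{Microlocal Multiplicities}
For $\pi$ irreducible, put $S_\pi=S_{\phi_\pi}$ and
\[
f_\pi(F)=[I(\phi_F):\pi].
\]
By \cite[Corollary 1.25]{ABV}, $(-1)^{\dim S_\pi}f_\pi$ is the stalk Euler characteristic of an intersection cohomology complex on $\overline{S_\pi}$. Its local system is determined by the tempered part $\tau$ of $\pi$.

Normalize characteristic cycles by $CC(1_Y)=(-1)^{\dim Y}[T^*_YX]$ for $Y$ smooth and closed. The cycle of a $K^\vee$-invariant function is supported on
\[
\Lambda=\{(F,\zeta)\mid \zeta\in\fk s,\ \zeta F_j\subset F_{j+1}\}\subset T^*X .
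\]
This is the union of the closures $\Lambda_S$ of the conormal bundles of the orbits. Write $CC(f)=\sum c_S(f)[\Lambda_S]$. For $S=S_\phi$ put
\[
m(\pi,\phi)=(-1)^{\dim S_\pi}c_S(f_\pi)\ge0,\qquad \eta(\phi)=\sum_\pi c_S(f_\pi)\,\pi .
\]
The micro-packet $\Pi(\phi)$ consists of the $\pi$ with $m(\pi,\phi)>0$. We have $m(\pi,\phi_\pi)=1$. By semicontinuity,
\begin{equation}\label{eq:semi}
\pi\in\Pi(\phi)\quad\Longrightarrow\quad S_\phi\subset\overline{S_\pi},\quad h_j(\pi)\le h_j(\phi),\quad\nu_c(\pi)\le\nu_c(\phi).
\end{equation}

\subsection{Translation}
Let $\St$ be the standard representation of the complexification of $G$. Let $x$ be a coordinate of $\la$, with $x\ge1$ if $\bF=\bR$. The functor $\CT_x$ tensors with $\St^*$, and projects on the infinitesimal character in which one $x$ is replaced by $x-1$. Let $X^-$ be the flag variety for the new infinitesimal character. Consider the pairs $(F,F^-)$ which differ only in that $F_x^-$ is a hyperplane in $F_x$ (and dually, if $\bF=\bR$). Let $q,p$ be the projections to $X,X^-$. The compatibility of the duality of \cite{ABV} with coherent continuation reads
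\begin{equation}\label{eq:hecke}
[\CT_xI(\phi_F):\pi]=(q_*p^*f_\pi)(F).
\end{equation}

\section{Theta Correspondence}

\subsection{Background Results}\label{s:back}
Let $\om$ be the Fock model of the oscillator representation for $(V,V')$, and $\om^\infty$ its smooth version. Put $\Theta(\pi)=(\om\otimes\pi^\vee)_{\fk g,K}$. This is a contravariant functor.
\begin{enumerate}
\item[(T1)] For $\pi$ irreducible, $\Theta(\pi)$ has finite length. If nonzero, it has a unique irreducible quotient $\theta(\pi)$, which determines $\pi$ \cite{H}. This quotient occurs once in $\Theta(\pi)$ \cite{GW}. The correspondences defined by $\om$ and $\om^\infty$ agree \cite{BS}.
\item[(T2)] If $d\ge0$, the infinitesimal character of $\Theta(\pi)$ is that of $\phi_\pi'$ \cite{P}.
\item[(T3)] Suppose $\pi'$ occurs with spaces $V_1,V_2$ which have the same character $\chi_V$ and lie in different Witt towers. Then the two values of $d$ have negative sum. The same holds if $G'$ is orthogonal and $\pi'$, $\pi'\otimes\det$ occur with $V_1$, $V_2$ \cite{SZ}.
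\item[(T4)] Suppose the Witt index of $V'$ exceeds $n$. Then $\Theta(\pi)\ne0$ for all irreducible $\pi$, and $\Theta(\pi)$ is irreducible if $\pi$ is also unitary. Separation of variables gives $\om\cong U(\fk g)\otimes_{U(\fk k)}\mathcal H$, with $\mathcal H$ the $K'$-harmonics. So $\Theta$ is exact, and $\Theta(\pi)|_{K'}$ depends only on $\pi|_K$. See \cite{LM}.
\item[(T5)] For the pair $GL(a,\bF)\times GL(a+k,\bF)$, the Langlands data of $\theta(\Sigma^\vee)$ are those of $\Sigma$ together with those of the trivial representation of $GL(k,\bF)$ \cite{M1,AB}.
\end{enumerate}

\subsection{Main Result}
Call $V_1$ a \emph{form of $V$} if it has the same type, dimension and character $\chi_V$. When $G'$ is orthogonal, $m(\pi',\cdot)$ does not change if $\pi'$ is tensored with $\det$. In this subsection we then identify $\pi'$ with $\pi'\otimes\det$.

\begin{theorem}\label{t:main}
Assume $d\ge0$, and let $\phi$ be any Langlands parameter for $G$.
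\begin{enumerate}
\item If $\theta(\pi)\neq0$, then $h_j(\theta(\pi))=h_j(\pi)$ for all $j>l$. Thus $\pi$ matches $\phi$ if and only if $\theta(\pi)$ matches $\phi'$.
\item If $\theta(\pi)\ne0$ and $\pi$ matches $\phi$, then
\[
m(\theta(\pi),\phi')=m(\pi,\phi).
\]
\item If $\pi'\in\Pi(\phi')$ matches $\phi'$, then $\pi'=\theta(\pi)$ for a unique form of $V$ and a unique $\pi$, and $\pi\in\Pi(\phi)$.
\end{enumerate}
\end{theorem}

The proof is completed in Section \ref{s:proof}.

\begin{corollary}
If $\theta(\pi)\neq0$, then $m(\theta(\pi),\phi_\pi')=1$. An irreducible $\pi'$ is a lift from a form of $V$ if and only if there is a $\phi$ such that $\pi'$ lies in $\Pi(\phi')$ and matches $\phi'$. In that case $\phi_{\theta(\pi')}$ is the largest such $\phi$ in the closure order.
\end{corollary}
\begin{proof}
Every $\pi$ matches $\phi_\pi$. The last assertion follows from (3) and \eqref{eq:semi}.
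\end{proof}

\begin{corollary}\label{c:bij}
Suppose $L(s,\phi)$ has no pole in $l+1+\bN$. Then $\theta$ is a multiplicity preserving bijection from the union of the packets $\Pi(\phi)$, over the forms of $V$, onto $\Pi(\phi')$. Here representations with $\theta(\pi)=0$ are discarded.
\end{corollary}
\begin{proof}
By \eqref{eq:semi}, every member of either packet matches the parameter.
\end{proof}

Let $\psi=\bigoplus\rho_i\boxtimes S_{b_i}$ be an Arthur parameter, with $S_b$ the $b$-dimensional representation of $SL(2)$. Then $\phi_\psi'$ comes from $\psi\oplus S_d$. Write $L(s,\rho_i)$ as $\Gamma_\bR(s+a_i)$ or $\Gamma_\bC(s+a_i)$. Corollary \ref{c:bij} proves the Adams conjecture for the whole packet provided that
\begin{equation}\label{eq:ineq}
\text{no }\ \frac{b_i-d}{2}-a_i\ \text{ is a positive integer.}
\end{equation}
This holds for all $d$ if $\psi$ is tempered, and for all $\psi$ if $d\ge\max b_i-1$. When \eqref{eq:ineq} fails, the theorem still applies to the members which match $\phi_\psi$.

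\begin{example}
Let $\psi=\bigoplus\rho_i\boxtimes S_{b_i}$ be of good parity, with all $\rho_i$ one dimensional and $b_1\ge b_2\ge\cdots$. This covers the unipotent parameters of good parity when $\bF=\bR$, and all parameters of good parity when $\bF=\bC$. After a twist, or a change of $\chi_V$, we may assume $\rho_1=1$. The other summands satisfy \eqref{eq:ineq} with $d=b_1$. By induction, every member of the packet is obtained from the trivial group by a chain of theta lifts and twists by characters, and all multiplicities are one. This is the real counterpart of the chains in \cite{B}; compare \cite{M3,BMSZ}.
\end{example}

\begin{example}\label{e:sharp}
Let $\pi$ be the trivial representation of $U(p,q)$, $\psi=S_n$, and $G'=U(r,r)$ with $d=2r-n\ge0$. Evaluation at $0$ in the Schr\"odinger model shows that $\theta(\pi)\ne0$. The positive exponents of $\pi$ are those of $\phi_\psi$ which exceed $(|p-q|-1)/2$. So $\pi$ matches $\phi_\psi$ exactly when $|p-q|\le d$, and then $\theta(\pi)$ is in the packet of $S_n\oplus S_d$.

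Suppose $|p-q|>d$. Apply Corollary \ref{c:bij} with the roles of $S_n$ and $S_d$ exchanged. Every member of the packet of $S_n\oplus S_d$ is a lift from some $U(p',q')$ with $p'+q'=d$. That group is not in the tower of $U(p,q)$. By (T3), $\theta(\pi)$ is \textbf{not} in the packet.
\end{example}

\section{Lifts Along a Witt Tower}

Throughout, ``$d$ is large'' means that $V'$ is far enough up its Witt tower, in terms of $n$ and the infinitesimal character $\la$ for $G$.

\subsection{Induced Modules}\label{s:ind}
We recall the induction principle \cite{Ku,AB}. Let $V=V_0\oplus\mathbb H^k$ and $V'=V_0'\oplus\mathbb H^k$, with parabolic subgroups $P,P'$. Use the mixed model $\om^\infty=\CS(V'^k)\hot\om^\infty_{V_0,V'}$. Restrict to $k$-tuples in the isotropic subspace fixed by $P'$, and apply the evaluation at zero $\om^\infty_{V_0,V'}\to\om^\infty_{V_0,V_0'}$. This gives a $P\times P'$-map to $\CS(M_k(\bF))\hot\om^\infty_{V_0,V_0'}$. The unipotent radicals act trivially on the target. After normalization, $(a,b)\in GL(k)\times GL(k)$ sends $\varphi(h)$ to $|\det ab^{-1}|^{l+(k+1)/2}\varphi(b^{-1}h\bar a)$. The Godement--Jacquet integral
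\[
\int_{GL(k,\bF)}\varphi(h)\,|\det h|^{l+(k+1)/2}\,\Sigma(h)\,dh
\]
converges when the exponents of $\Sigma$ exceed $-l-1$. For $\tau$ irreducible, it yields a map
\begin{equation}\label{eq:ind}
\Theta(\Sigma^*\rtimes\tau)\longrightarrow\Sigma\rtimes\theta(\tau).
\end{equation}
This map is onto. Indeed, the linearly independent isotropic $k$-tuples form one $G'$-orbit, closed in the set of all independent $k$-tuples. So every compactly supported smooth section on that orbit is a restriction.

\begin{proposition}\label{p:irr}
Let $d$ be large. Then $\Theta(\pi)$ is irreducible for every irreducible $\pi$ with infinitesimal character $\la$. Extend $\theta$ linearly to the Grothendieck group. For $\tau$ tempered and $\delta\rtimes\tau$ of infinitesimal character $\la$,
\[
\theta(\delta\rtimes\tau)=\delta\rtimes\theta(\tau).
\]
\end{proposition}
\begin{proof}
Let $\tau$ be irreducible and tempered. If $\Sigma$ is tempered with generic continuous parameter, $\Sigma^*\rtimes\tau$ is irreducible and unitary. Then \eqref{eq:ind} is an isomorphism by (T4). Now the $K'$-types of both sides of \eqref{eq:ind} are additive in $\Sigma$. For $\Sigma$ standard they do not depend on the continuous parameter. So they always agree, and \eqref{eq:ind} is an isomorphism whenever the integral converges. For large $d$ this covers all the $\Sigma$ and $\Sigma^*$ which occur at $\la$.

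Let $\pi$ be the Langlands quotient of $\Sigma\rtimes\tau$. By exactness,
\[
\Sigma\rtimes\theta(\tau)\twoheadrightarrow\Theta(\pi)\hookrightarrow\Sigma^*\rtimes\theta(\tau).
\]
Thus $\theta(\pi)$ is a quotient of the first module. By Section \ref{s:lang} it is a submodule of the last. Use induction on $\sum\nu_i^2$. By (L1), the cokernel of the second map has only constituents $\theta(\pi_1)$ with $\pi_1\ne\pi$. So $\theta(\pi)$ is a submodule of $\Theta(\pi)$. It occurs once and is the unique irreducible quotient, so it equals $\Theta(\pi)$. The formula now follows from \eqref{eq:ind}.
\end{proof}

\subsection{Descending the Tower}
Here $d$ may have either sign. Write $\om_k$ and $\theta_k$ for the objects attached to $(V,V'\oplus\mathbb H^k)$. Let $\xi_k$ be the character $|\det|^{l+(k+1)/2}$ of $GL(k,\bF)$. Its Langlands data are $|\cdot|^{l+k},\dots,|\cdot|^{l+1}$.

\begin{lemma}\label{l:hom}
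For $k\ge n$,
\[
\Hom\big(\om_k^\infty,\ \pi\hot(\xi_k^{-1}\rtimes\pi')\big)=\Hom(\om^\infty,\ \pi\hot\pi').
\]
\end{lemma}
\begin{proof}
We have $\om_k^\infty=\CS(V^k)\hot\om^\infty$. Evaluation at $0$ is equivariant for the parabolic subgroup, with normalized character $\xi_k^{-1}$. By Frobenius reciprocity, it is enough to show that a $GL(k)$-invariant functional on $\CS(V^k)$ is a multiple of this evaluation. After a Fourier transform, we must show that an invariant generalized function $u$ on $n\times k$ matrices is constant.

Subtract a constant so that $u$ vanishes on the open orbit. Suppose $u\ne0$, and let $a<n$ be the largest rank on its support. Where $a$ given rows are independent, $GL(k)$ moves them to $(1_a\ 0)$. There $u$ is determined by its restriction to the matrices $\left(\begin{smallmatrix}1_a&0\\y&z\end{smallmatrix}\right)$. This restriction is supported on $z=0$, so it is a sum of terms of negative degree in $z$. It is also invariant under $z\mapsto tz$. So it is zero, a contradiction.
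\end{proof}

\begin{proposition}\label{p:tower}
Let $\pi,\pi'$ be irreducible representations of $G,G'$, and let $k$ be large.
\begin{enumerate}
\item If $\pi'=\theta(\pi)$, then $\nu_c(\theta_k(\pi))\ge\nu_c(\pi')+\nu_c(\xi_k)$ for all $c>0$.
\item If $d\ge0$, then $\pi'=\theta(\pi)$ if and only if $\theta_k(\pi)=\pi'+\xi_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{l:hom} and Proposition \ref{p:irr}, $\pi'=\theta(\pi)$ if and only if $\theta_k(\pi)$ embeds in $\xi_k^{-1}\rtimes\pi'$. Let $Y$ be any irreducible submodule of this induced module. Let $(\Sigma,\tau)$ be the Langlands data of $\pi'$. Then $Y\subset A\rtimes\tau$, where $A=\xi_k^{-1}\times\Sigma^*$.

Apply the construction of Section \ref{s:ind} to $GL(a)\times GL(a+k)$: restrict a Schwartz function on $(a+k)\times a$ matrices to a square block, and integrate. The integral converges, because the exponents of $\Sigma^*$ exceed the smallest exponent of $\xi_k^{-1}$. So, up to a twist, $\Sigma^*\times\xi_k^{-1}$ is a quotient of a big theta lift. By (T5) it has a unique irreducible quotient $B$, whose Langlands data are those of the two factors together. By the Gelfand--Kazhdan involution, $B$ is the unique irreducible submodule of $A$.

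Evaluation at the identity maps $Y$ onto a nonzero submodule of $A\otimes\tau$, which must contain $B\otimes\tau$. So the exponents of $B\otimes\tau$ are exponents of $Y$. Now (L2) gives $\nu_c(Y)\ge\nu_c(\pi')+\nu_c(\xi_k)$, which proves (1).

If $d\ge0$, then $Y$ is a constituent of the standard module of $\pi'+\xi_k$. Since $\sum\nu_i^2=2\int_0^\infty\nu_c\,dc$, (L1) forces $Y=\pi'+\xi_k$. This proves (2).
\end{proof}

\subsection{Translation}

\begin{lemma}\label{l:trans}
Let $d\ge0$, let $\pi$ have a generalized infinitesimal character, and let $x\neq-l$ be one of its coordinates. Then $\Theta(\CT_x\pi)\cong\CT_x\Theta(\pi)$.
\end{lemma}
\begin{proof}
Let $w_{ik}$ be the operator on $\om$ given by the basis vector $e_i\otimes e_k'$ of $\St\otimes\St'$ in the Heisenberg algebra. Let $\partial_{ik}$ be the dual operators, so that $[\partial_{ik},w_{ik}]=1$. Define equivariant maps between $\om\otimes\St$ and $\om\otimes\St'^*$ by
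\[
a(v\otimes e_i)=\sum_kw_{ik}v\otimes e_k'^*,\qquad b(v\otimes e_k'^*)=\sum_i\partial_{ik}v\otimes e_i .
\]
The Lie algebras act by symmetrized products of these operators. Therefore $ba=\Omega+n'/2$ and $ab=-\Omega'-n/2$. Here $2\Omega$ is the Casimir operator of $\om\otimes\St$ minus those of the two factors, and $\Omega'$ is defined likewise for $G'$. The invariant forms are chosen so that the weights of $\St,\St'$ have length one.

Tensor with $\pi^\vee$ and take coinvariants. We get maps between $\Theta(\pi\otimes\St^*)$ and $\Theta(\pi)\otimes\St'^*$. By (T2) they restrict to maps between $\Theta(\CT_x\pi)$ and $\CT_x\Theta(\pi)$. The Casimir operator acts on $\St$ by $n+\epsilon$, where $\epsilon=0,-1,1$ for $G$ unitary, orthogonal, symplectic. Note that $d=n'-n-\epsilon$. The generalized eigenvalue of $2\Omega$ is $2x-1-n-\epsilon$, and that of $2\Omega'$ is $1-2x-n'+\epsilon$. So $ba$ and $ab$ both have the single eigenvalue $x+l\ne0$.
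\end{proof}

When $\bF=\bC$, the dual argument applies to the functor which raises a coordinate $x\ne l$.

\section{The Kraft--Procesi Slice}

In this section $\la$ is fixed and $d$ is large. In particular, the coordinates of $\la$ in $l+\bZ$ lie strictly between $-l$ and $l$. When $\bF=\bR$ we take $l$ even. When $G'$ is orthogonal, $\theta$ in a character identity stands for $\theta+\theta\otimes\det$.

\subsection{Removing a Row}\label{s:row}
We have $E'=E\oplus Z$, where $Z$ has a basis $z_{-l},\dots,z_l$ with $z_j$ in degree $j$. Adding $Z$ embeds $X$ in $X'$, and sends $S=S_\phi$ into $S'=S_{\phi'}$. Let $e\in\fk s'$ be zero on $E$, with $ez_j=z_{j+1}$. Complete it to a Lie triple supported on $Z$, with $f\in\fk s'$. Let $\CS=e+\fk h'^f$ be the Slodowy slice, and $\mu:T^*X'\to\fk h'$ the moment map. The next lemma is the row removal of \cite{KP}, lifted to cotangent bundles.

\begin{lemma}
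The map $(F,\zeta)\mapsto(F,\zeta+e)$ is an isomorphism $T^*X\cong\mu^{-1}(\CS)$.
\end{lemma}
\begin{proof}
If $eF'_j\subset F'_{j+1}$ for all $j$, then $\operatorname{im}e^{l+j}\subset F'_j\subset\ker e^{l+1-j}$. So $\mu^{-1}(e)=X$. The variety $\mu^{-1}(\CS)$ is smooth. Each of its components meets $\mu^{-1}(e)$, because $\mu$ is proper and $\CS$ contracts to $e$. Its dimension is $2\dim X'-\dim H'e$. Counting nonzero weights in the summands of $\fk h'$ which involve $Z$ shows that this is $2\dim X$. So the closed submanifold $T^*X$ is all of it.
\end{proof}

Put $\fk m=[\fk h',f]$ and $\fk m_0=\fk m\cap\fk k'^\vee$. The map $(a,\zeta)\mapsto e^{\operatorname{ad}a}\zeta$ identifies $\fk m\times\CS$ with $\fk h'$ near $e$, compatibly with the involution. So in a neighborhood of $\mu^{-1}(e)$,
\begin{equation}\label{eq:prod}
T^*X'\cong\fk m\times T^*X,\qquad\Lambda'\cong\fk m_0\times\Lambda,\qquad\Lambda_{S'}\cong\fk m_0\times\Lambda_S .
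\end{equation}
For the last identification, note that $\fk m_0\times\Lambda_S$ has full dimension in $\Lambda'$, and that its general point lies over $S'$. All three are equivariant for compact subgroups of $K^\vee$.

For an invariant function $g$ on $X'$, define the function $\Phi g$ on $X$ by
\[
c_S(\Phi g)=c_{S'}(g)\qquad\text{for all }S.
\]
Then $CC(g)=\fk m_0\times CC(\Phi g)$ near $\mu^{-1}(e)$. We will show that $\Phi f_{\theta(\pi)}=\pm f_\pi$.

\subsection{Localization}
Let $T=\bC^\times$. For a $T$-module or bundle $M$, let $w(M)$ be the product of its nonzero weights. The following is a form of Rossmann's formula \cite{R}.

\begin{lemma}\label{l:loc}
Let $T$ act on a smooth projective variety $X$. Let $X_M$ be a fixed component, with normal bundle $\CN$, and let $g$ be an invariant constructible function. Localize the class of $CC(g)$ in the equivariant Borel--Moore homology of its support. The top dimensional term of the contribution of $T^*X_M$ is $CC(g|_{X_M})/w(\CN^*)$.
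\end{lemma}
\begin{proof}
By equivariant resolution we may assume $g=q_*1_Y$, with $Y$ smooth and projective. Then $CC(g)$ is $(-1)^{\dim Y}$ times the direct image of the localized Euler class of the section $dq^*$ of $T^*Y$ over $Y\times_XT^*X$. Let $Y_0$ be a fixed component over $X_M$, with normal bundle $\CN_0$. By the localization formula, it contributes the analogous class for $Y_0\to X_M$ times $w(\CN_0^*)/(w(\CN_0)w(\CN^*))$, plus terms of lower dimension. Now $w(\CN_0^*)/w(\CN_0)=(-1)^{\dim Y-\dim Y_0}$. Also $g|_{X_M}=\sum q_*1_{Y_0}$, since a fiber and its fixed set have the same Euler characteristic.
\end{proof}

Let $\sigma(\phi)=\prod(-1)^{l-x}$, the product over the coordinates $x\in l+\bZ$ of the infinitesimal character. When $\bF=\bR$, one coordinate is taken from each pair $\pm x$. Write $\phi_F=\phi_1\oplus\phi_0\oplus\phi_1^*$ with $\phi_0$ discrete. Let $\delta$ be as in \eqref{eq:std}, and let $X_0$ be the flag variety of $\phi_0$.

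\begin{proposition}\label{p:loc}
For every irreducible representation $\pi'$ of $G'$,
\[
(\Phi f_{\pi'})(F)=(-1)^{\dim X_0}\,\sigma(\phi_F)\,\sigma(\phi_0)\,[\delta\rtimes\eta(\phi_0'):\pi'].
\]
\end{proposition}
\begin{proof}
Let $T\subset K^\vee$ act trivially on $\phi_0$, and with distinct positive weights on the irreducible summands of $\phi_1$. Near $F$, the fixed sets in $X$ and $X'$ are $X_1\times X_0$ and $X_1\times X_0'$. In the first, the orbit of $F$ is open. So the coefficient of its conormal bundle in the cycle of the restriction of $\Phi f_{\pi'}$ is $(-1)^{\dim X_1+\dim X_0}(\Phi f_{\pi'})(F)$. By \eqref{eq:std}, the corresponding coefficient for $f_{\pi'}$ is $(-1)^{\dim X_1}[\delta\rtimes\eta(\phi_0'):\pi']$. By \eqref{eq:prod} and Lemma \ref{l:loc}, the two differ by the factor $w(\CN'^*/\CN^*)/w(\fk m_0)$.

The weights in the numerator and denominator agree up to sign, so we count the negative ones. Take a basis vector of $\phi_1$ in degree $x\in l+\bZ$. If $\bF=\bR$, it gives $l-x$ negative weights in the numerator, and the even number $l$ in the denominator. If $\bF=\bC$ and the dual vector has degree $x^*$, the counts are $(l-x)+(l+x^*)$ and $2l$. In both cases the factor is $\sigma(\phi_F)\sigma(\phi_0)$.
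\end{proof}

\subsection{Discrete Series}

\begin{proposition}\label{p:ds}
Let $\phi$ be a discrete series parameter. Then
\[
(-1)^{\dim X}\sigma(\phi)\,\eta(\phi')=\sum_V\varepsilon(V)\,\theta(I(\phi)).
\]
The sum is over the forms of $V$. The sign $\varepsilon(V)$ depends only on $d$ and the Witt towers of $V$ and $V'$.
\end{proposition}
\begin{proof}
Let $x_1>\dots>x_r$ be the coordinates of $\phi$. Let $\phi_+$ be obtained by raising them until they are sufficiently regular and much larger than $l$. By \cite{Ar}, $\Pi(\phi_+')$ is the Adams--Johnson packet, with all multiplicities one. It consists of modules $A_{\fk q}(\la)$ with Levi subgroup $U(1)^r\times G(V^\circ)$, one for each choice of $r$ signs. By \cite{A,Li}, these are the lifts $\theta(\tau_+)$ of the discrete series with parameter $\phi_+$, on all the forms of $V$. (For orthogonal $G'$ there is a second such packet, the twist by the spinor norm. Proposition \ref{p:tower} excludes it, since the parameter of the lift contains $|\cdot|^l$.)

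The orbit of such a module has codimension $\ell$ in $X'_+$, where $\ell$ is the integer part of half the dimension of the symmetric space of $G(V^\circ)$. Thus
\begin{equation}\label{eq:aj}
\eta(\phi_+')=\sum(-1)^{\dim X_+'-\ell}\,\theta(\tau_+).
\end{equation}

Let $\CT$ be the product of the functors $\CT_x$ which lower $\phi_+$ to $\phi$, the smallest coordinate first. Then $\CT I(\phi_+)=I(\phi)$. By (T4) and Lemma \ref{l:trans}, $\CT\theta(\tau_+)=\theta(\CT\tau_+)$.

Now consider one step, from a discrete parameter $\phi_a$ to the next one $\phi_b$. Let $F,F^-$ be the flags of $\phi_a',\phi_b'$. By \eqref{eq:hecke}, the coefficient of $\pi'$ in $\CT_x\eta(\phi_a')$ is the multiplicity of $CC(q_*p^*f_{\pi'})$ along the conormal bundle of the orbit of $F$. Both parameters are of Arthur type. So $(F,e)$ and $(F^-,e)$ are regular conormal vectors, each lying on only one component \cite[Proposition 22.9]{ABV}.

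A flag $F'$ paired with $F$ contributes at $(F,e)$ only if $F'_x\supset F_{x+1}+eF_{x-1}$. The right side is already a hyperplane in $F_x$, so $F'=F^-$. The intersection which computes the direct image is therefore proper over $(F,e)$, and
\[
\CT_x\eta(\phi_a')=(-1)^{\dim p}\,n_x\,\eta(\phi_b')
\]
with $n_x$ a positive integer. Here $\dim p$ is the dimension of the fibers of $p$. It is $1$ if $x-1\le l$, and $0$ otherwise.

So $\CT\eta(\phi_+')$ is a positive integer multiple of $(-1)^r\sigma(\phi)\eta(\phi')$. On the other hand, \eqref{eq:aj} shows that it is a signed sum of the $\theta(\tau)$, for $\tau$ in $I(\phi)$. These are nonzero and distinct, by (T1), (T3) and (T4). So the integer is $1$, and the formula holds with the signs
\[
(-1)^{r+\dim X_+'-\dim X-\ell}.
\]

It remains to check that these depend only on $d$ and the towers. The difference $\dim X'_+-\dim X$ is $rd$ plus a number independent of $r$. If $\bF=\bC$, the parity of $r$ and the signature of $V^\circ$ are fixed by $d$ and the towers. If $\bF=\bR$, then $r(d+1)$ is even. For symplectic $G'$, the space $V^\circ$ depends only on $d$. For orthogonal $G'$, it has signature $(l+1+t,l+1-t)$ for some $t$. Then $\ell=\lfloor((l+1)^2-t^2)/2\rfloor$ is even, because $l$ is even.
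\end{proof}

\subsection{The Case of Large $d$}

\begin{theorem}\label{t:large}
Under the assumptions of this section, $m(\theta(\pi),\phi')=m(\pi,\phi)$ for all $\pi$ and $\phi$ with infinitesimal character $\la$. Every member of $\Pi(\phi')$ is a lift from a form of $V$, up to $\det$ if $G'$ is orthogonal.
\end{theorem}
\begin{proof}
Propositions \ref{p:loc}, \ref{p:ds} and \ref{p:irr}, with \eqref{eq:std}, give
\[
(\Phi f_{\pi'})(F)=\sigma(\phi_F)\sum_V\varepsilon(V)\,[\theta(I(\phi_F)):\pi'].
\]
The sign $\sigma(\phi_F)$ depends only on $\la$. So $\Phi f_{\pi'}=0$ if $\pi'$ is not a lift, and $\Phi f_{\theta(\pi)}=\pm f_\pi$ by (T1) and (T3). Now apply $c_S$.
\end{proof}

\section{Beyond the Stable Range}

\subsection{Cancellation}
The next lemma concerns a single group. It is modeled on the cancellation theorem of \cite{Bo}.

\begin{lemma}\label{l:cancel}
Let $j>0$ be in $l+\bZ$, and $\chi=|\cdot|^j$. If $h_j(\pi)=h_j(\phi)$ and $h_{j+1}(\pi)=h_{j+1}(\phi)$, then
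\[
m(\pi+\chi,\ \phi\oplus\chi\oplus\chi^{-1})=m(\pi,\phi).
\]
\end{lemma}
\begin{proof}
We may assume that $S=S_\phi$ and $O=S_\pi$ lie in the same $X$, since otherwise both sides vanish. Add to $E$ a hyperbolic pair $u,u^*$ in degrees $j,-j$. This embeds $X$ in a flag variety $X_1$. The image is open and closed in the fixed set of the torus $T=SO(\bC u+\bC u^*)\subset K_1^\vee$. Let $S_1,O_1$ be the $K_1^\vee$-orbits through $S,O$. They meet $X$ exactly in $S,O$. Choose $F\in S$ and a $T$-stable slice $\CN_1$ to $S_1$ at $F$. Then $\CN=\CN_1\cap X$ is a slice to $S$. We claim that
\begin{equation}\label{eq:slice}
O_1\cap\CN_1=O\cap\CN\qquad\text{near }F .
\end{equation}

By hypothesis, $R_j$ and $R_{-j}$ have the same dimensions on $O$ as on $S$, and so the same dimensions on $O_1$ as on $S_1$. At a point of $X$, the nonzero $T$-weight spaces of the isotropy algebra in $\fk k_1^\vee$ are $u\wedge R_{-j}$ and $u^*\wedge R_j$. Hence $\dim O_1-\dim O=\dim S_1-\dim S$. So the two manifolds in \eqref{eq:slice} have the same dimension, and the second is open and closed in the first.

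Let $F_1\in O_1\cap\CN_1$ be near $F$. Since the dimensions do not jump, its spaces $R_j$ and $R_{-j}$ contain vectors near $u$ and $u^*$. As $R_j\subset R_{-j}$ and $R_j$ is isotropic, we can take them to be a hyperbolic pair. The torus of the plane they span fixes $F_1$. So an element of $K_1^\vee$ near the identity moves $F_1$ into $X$, and then into $\CN$. Join this element to the identity by a short path, and project the resulting path of flags to $\CN_1$ along the orbits. This connects $F_1$ to $\CN$ inside $O_1\cap\CN_1$, and proves \eqref{eq:slice}.

The representations $\pi$ and $\pi+\chi$ have the same tempered part, so their local systems agree on \eqref{eq:slice}. Their intersection cohomology complexes then have the same restriction to the slices, up to shift. The microlocal multiplicities are determined by these restrictions.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:proof}
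Choose $k$ so that Proposition \ref{p:tower} and Theorem \ref{t:large} apply to $V'\oplus\mathbb H^k$. For a parameter $\phi$ of $G$, let $\phi'_k$ be the resulting parameter for that space. It is $\phi'$ plus the characters $|\cdot|^{\pm j}$, $l<j\le l+k$.

\medskip
(1) Let $\pi'=\theta(\pi)$ and $j>l$. Then $\pi'+\xi_k=\theta_k(\pi)$ lies in $\Pi((\phi_\pi)'_k)$. Since $h_j$ is additive, \eqref{eq:semi} gives $h_j(\pi')\le h_j(\pi)$. When $\bF=\bR$, the same argument bounds both numbers $\dim F_j\cap E^\pm$.

Let $\bar h_j$ be the number of characters $z^p\bar z^q$ of $\bC^\times$ in the parameter with $p,q\in j+\bN$. It equals $h_j$ if $\bF=\bC$, and the sum of the two numbers above if $\bF=\bR$. So it is enough to prove $\bar h_j(\pi)\le\bar h_j(\pi')$.

We first show that
\begin{equation}\label{eq:nu}
\nu_c(\pi)\le\nu_c(\theta(\pi))\qquad\text{for all }c>0.
\end{equation}
Exchange the roles of the two groups, and let $Y$ be the lift of $\pi'$ far up the tower of $V$. Let $\xi$ be the corresponding character. Proposition \ref{p:tower}(1) gives $\nu_c(Y)\ge\nu_c(\pi)+\nu_c(\xi)$. Theorem \ref{t:large} and \eqref{eq:semi} give $\nu_c(Y)\le\nu_c(\pi')+\nu_c(\xi)$. This proves \eqref{eq:nu}.

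Let $t$ be a large even integer. Add $t$ to the coordinates of the infinitesimal characters which lie in $j+\bN$, and subtract it from those in $-j-\bN$. No wall is crossed, so translation gives irreducible representations $\pi_t,\pi_t'$ with the same flags as $\pi,\pi'$. Let $\CT$ be a product of one-step functors which moves the coordinates back, the innermost ones first. None of the steps is excluded in Lemma \ref{l:trans}, since $j>l$. All constituents of $\CT\pi_t$ are $\pi$, so $\CT\Theta(\pi_t)=\Theta(\CT\pi_t)$ maps onto $\pi'$. The adjoint of $\CT$ sends $\pi'$ to a module all of whose constituents are $\pi'_t$. Hence $\theta(\pi_t)=\pi_t'$.

Exactly $\bar h_j(\pi)$ exponents of $\pi_t$ are $t+O(1)$, and the others are at most $t/2+O(1)$. So for $c=3t/4$ we have $\nu_c(\pi_t)=\bar h_j(\pi)\,t/4+O(1)$, and likewise for $\pi'_t$. Apply \eqref{eq:nu} to $\pi_t$ and let $t\to\infty$. This gives $\bar h_j(\pi)\le\bar h_j(\pi')$. The second assertion of (1) follows, because $h_j(\phi')=h_j(\phi)$ for $j>l$.

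\medskip
(2) Suppose that an irreducible $\pi'$ matches $\phi'$. Apply Lemma \ref{l:cancel} for $j=l+1,\dots,l+k$ in turn. Its hypothesis is preserved at each step, by additivity. We get
\begin{equation}\label{eq:last}
m(\pi',\phi')=m(\pi'+\xi_k,\ \phi'_k).
\end{equation}
If $\pi$ matches $\phi$, this applies to $\pi'=\theta(\pi)$ by (1). By Proposition \ref{p:tower}, the right side is $m(\theta_k(\pi),\phi_k')$. This equals $m(\pi,\phi)$ by Theorem \ref{t:large}.

\medskip
(3) If $\pi'\in\Pi(\phi')$ matches $\phi'$, then \eqref{eq:last} puts $\pi'+\xi_k$ in $\Pi(\phi_k')$. By Theorem \ref{t:large}, after tensoring with $\det$ if necessary, it equals $\theta_k(\pi)$ for some form of $V$ and some $\pi\in\Pi(\phi)$. Then $\pi'=\theta(\pi)$ by Proposition \ref{p:tower}(2). Uniqueness follows from (T1) and (T3). \qed

\end{document}
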